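\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{cons}[equation]{Construction}
\newtheorem*{conventions}{Notation and Conventions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\zp}{\mathbb{Z}_{(p)}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\per}{[\beta^{\pm1}]}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mmod}{/\!\!/}
\DeclareMathOperator{\HH}{HH}
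\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\title{Hodge-to-de Rham degeneration for $\Z/2$-graded DGAs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $\Z/2$-graded degeneration conjecture of Kontsevich--Soibelman and Katzarkov--Kontsevich--Pantev: the Hodge-to-de Rham spectral sequence of a smooth and proper differential $\Z/2$-graded algebra over a field of characteristic zero degenerates. The $\Z$-graded case is a theorem of Kaledin. We also treat families. Over any evenly graded commutative $\Q$-algebra, the Hochschild homology of a smooth and proper algebra is projective and its circle action is trivial.

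The proof combines the cyclotomic Frobenius with the odd cell decompositions that Bay{\i}nd{\i}r and Land used to study DGAs with polynomial homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the non-commutative Hodge-to-de Rham spectral sequence of a differential $\Z/2$-graded algebra. Such algebras are common in mirror symmetry, since categories of matrix factorizations and Fukaya categories are in general only $\Z/2$-graded. Degeneration of the spectral sequence is the first requirement for a Hodge theory of these categories \cite{KKP}.

We begin by fixing the setting. For a commutative ring $\Lambda$, let $\Lambda\per$ be the commutative DGA with $|\beta|=2$ and zero differential. A $\Z/2$-graded DGA over $\Lambda$ is the same as a DGA over $\Lambda\per$. We regard it as an $\bE_1$-algebra over the corresponding $\bE_\infty$-ring. An algebra $A$ over an $\bE_\infty$-ring $B$ is \emph{proper} if it is a perfect $B$-module, and \emph{smooth} if it is a perfect $A\otimes_BA^{\mathrm{op}}$-module.

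The circle group $\T$ acts on the Hochschild homology $\HH(A/B)$. The homotopy fixed points and the Tate construction are the negative and periodic cyclic homology, $\HC^-(A/B)$ and $\HP(A/B)$. If $B$ is an evenly graded commutative ring, such as $\Lambda\per$, the homotopy fixed point spectral sequence has the form
\begin{equation}\label{eq:hdr}
\HH_*(A/B)[u]\Longrightarrow \HC^-_*(A/B),\qquad |u|=-2.
\end{equation}
This is the \emph{Hodge-to-de Rham spectral sequence}. It agrees with the one defined by the Hochschild complex and Connes' operator \cite{Hoyois}. It \emph{degenerates} if all its differentials vanish.

\begin{conj}[{\cite[\S 9]{KS}, \cite[\S 2.2]{KKP}}]\label{conj}
The Hodge-to-de Rham spectral sequence of a smooth and proper $\Z/2$-graded DGA over a field of characteristic zero degenerates.
\end{conj}

\subsection{Previous results}
Kaledin proved the $\Z$-graded version of the conjecture \cite{Kal08,Kal17} by adapting the method of Deligne and Illusie \cite{DI}. Mathew gave a proof using topological Hochschild homology, and extended the theorem to families over commutative $\Q$-algebras \cite{Mathew}. Both authors reduce modulo a prime that is large compared with the range of degrees in which Hochschild (co)homology is non-zero. In the $2$-periodic setting this range is unbounded, so there is no such prime.

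Conjecture~\ref{conj} is known for several classes of geometric origin. For matrix factorizations, Efimov \cite{Efimov} identified the spectral sequence with that of the twisted de Rham complex. Its degeneration is the theorem of Barannikov and Kontsevich, see \cite{Sabbah,OV}. Halpern-Leistner and Pomerleano \cite{HLP} treated equivariant Landau--Ginzburg models. For Fukaya categories satisfying a non-degeneracy hypothesis, degeneration follows from Ganatra's cyclic open-closed map \cite{Ganatra}. To our knowledge, the general case has remained open.

\subsection{Degeneration results}
Our main result is Conjecture~\ref{conj}. Put $t=\beta u$, an element of degree zero. Dimensions of $2$-periodic vector spaces are counted in degrees $0$ and $1$.

\begin{introthm}[Degeneration]\label{ThmA}
Let $K$ be a field of characteristic zero, and let $A$ be a smooth and proper algebra over $B=K\per$. Then \eqref{eq:hdr} degenerates. Equivalently, $\HC^-_*(A/B)$ is free over $K[[t]]\per$, or again
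\[\dim_{K((t))}\HP_*(A/B)=\dim_K\HH_*(A/B).\]
\end{introthm}

By Morita invariance, the same holds for smooth and proper $\Z/2$-graded DG-categories. We then pass to an arbitrary base, which need not be reduced or noetherian.

\begin{introthm}[Families]\label{ThmB}
Let $B$ be an evenly graded commutative $\Q$-algebra with zero differential, and let $A$ be a smooth and proper $B$-algebra.
\begin{enumerate}
\item The $B$-module $\HH_*(A/B)$ is finitely generated and projective. Hence its formation commutes with base change.
\item The spectral sequence \eqref{eq:hdr} degenerates, and $\HH(A/B)$ is equivariantly equivalent to a $B$-module with trivial $\T$-action.
\end{enumerate}
\end{introthm}

For $B$ concentrated in degree zero this recovers the theorems of Kaledin and Mathew. It also covers $\Z/2n$-graded DGAs for every $n\geq1$. For $B=\Lambda\per$, it shows that the even and odd Hochschild numbers are locally constant in $\Z/2$-graded families.

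Both theorems are deduced from the following inequality, which holds at every prime.

\begin{introthm}[Reduction modulo $p$]\label{ThmC}
Let $p$ be a prime and $A$ a smooth and proper $\zp\per$-algebra. Then
\[\dim_{\fp((t))}\HP_*\big(A_{\fp}/\fp\per\big)\ \geq\ \dim_\Q\HH_*\big(A_\Q/\Q\per\big).\]
\end{introthm}

\subsection{Proof ingredients}
We prove Theorem~\ref{ThmC} by semicontinuity. We construct an even $\bE_\infty$-ring $R$ with $\pi_*R=\zp[s]\per$ and a perfect $R$-module $X$. The generic rank of $X$ is the right hand side of the inequality, and the dimension of one of its fibres is the left hand side.

For a $\Z$-graded algebra, this role is played by topological Hochschild homology relative to $\sph[z]$, as in the work of Bhatt, Morrow, and Scholze \cite[\S 11]{BMS}. For an algebra over $B=\zp\per$, one would like to work relative to a spherical lift of $\beta$ as well. But the lift $\sph\per$ of \cite{Lurie} is only an $\bE_2$-ring, and the Frobenius comparison we need relies on symmetric monoidal structures. We therefore keep the class $d\log\beta$. This gives a perfect module over an $\bE_\infty$-$R$-algebra $T$ whose homotopy is exterior on $d\log\beta$. The two sides of Theorem~\ref{ThmC} come from two $\bE_\infty$-maps
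\[R[1/p]\xleftarrow{\ \psi\ }T\xrightarrow{\ \varphi\ }B^{tC_p}.\]

To compare them, we use the key idea of Bay{\i}nd{\i}r and Land \cite[\S 2]{BL}. They build DGAs from $\bE_1$-cells of odd dimension, modelled on the sequence $\Omega\CP^1\to\Omega\CP^2\to\cdots$. They observe that a map from such an algebra to an even one is unique up to homotopy, and they use this to decide when a map extends over the next cell. In our situation, this argument and the existence of $\psi$ show that $T$ is the group algebra $R[S^1]$ as an $\bE_1$-$R$-algebra. Uniqueness then forces $\psi$ and $\varphi$ to factor through one and the same $\bE_1$-map $T\to R$. Base change along this map produces $X$.

The other ingredients have the following origins. The duality argument showing that the Frobenius is an equivalence is that of \cite{AMN,Mathew}, and builds on the K\"unneth theorem of \cite{BM}. Deducing degeneration from a rational splitting of Hodge--Tate type goes back to Faltings \cite{Faltings}; the module $X$ is an analogue of the diffracted Hodge complex of \cite[\S 4.7]{APC}. The passage to families follows the length argument of Deligne \cite[\S 5]{Deligne}, which is also used in \cite{Mathew}.

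\subsection{Applications to Calabi--Yau algebras}
Degeneration is a hypothesis in a number of constructions with smooth and proper Calabi--Yau algebras. Examples are the deformation theory in \cite[\S 4]{KKP} and the categorical curve counting invariants of \cite{Costello}. Theorem~\ref{ThmA} verifies this hypothesis in the $\Z/2$-graded case. We record one direct consequence of Theorem~\ref{ThmB}; the definitions are recalled in Section~\ref{sec:CY}.

\begin{introcor}\label{CorD}
Let $\Lambda$ be an artinian local $\Q$-algebra with residue field $K$, and let $A$ be a smooth and proper $\Lambda\per$-algebra. Every weak Calabi--Yau structure on $A_K$ lifts to a Calabi--Yau structure on $A$. If one exists, the Hochschild cohomology of $A$ is free over $\Lambda\per$ and surjects onto that of $A_K$.
\end{introcor}

\begin{conventions}\leavevmode
\begin{enumerate}
\item All constructions are derived. Algebras are $\bE_1$-algebras unless we say otherwise, and $\Alg(R)$ is the $\infty$-category of $R$-algebras.
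\item A spectrum is \emph{even} if its odd homotopy groups vanish. An evenly graded commutative ring is regarded as an $\bE_\infty$-ring through the commutative DGA with zero differential.
\item For a $\Lambda\per$-algebra $A$ and a ring map $\Lambda\to\Lambda'$, we write $A_{\Lambda'}=A\otimes_\Lambda\Lambda'$.
\item For a domain $\Lambda$ and a graded $\Lambda\per$-module $V$, we put $\rk V=\rk_\Lambda V_0+\rk_\Lambda V_1$. Over a field we write $\dim V$.
\item We write $\T$ for the circle acting on Hochschild homology, and $S^1=\Omega\CP^\infty$ for the circle appearing in the cell decomposition.
\end{enumerate}
\end{conventions}

\section{Algebras with exterior homotopy}\label{sec:cells}

Let $R$ be an $\bE_\infty$-ring. We first recall the odd cell decomposition of $R[S^1]$ (\S\ref{sec:circle}). We then give a criterion for recognizing this algebra (\S\ref{sec:criterion}).

\subsection{The odd cells of the circle}\label{sec:circle}
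For an $R$-algebra $A$ and $x\in\pi_kA$, let $A\mmod x$ be the pushout of $R\leftarrow R[X_k]\to A$ in $\Alg(R)$. Here $R[X_k]$ is the free algebra on a class of degree $k$, which is sent to $0$ and to $x$ respectively. The next two lemmas are the arguments of \cite[\S\S 2.1--2.2]{BL}, carried out over $R$.

\begin{lemm}\label{lemm:cells}
The $R$-algebra $R[\Omega\CP^1]$ is free on a class of degree $1$. For $n\geq1$ there is a class $v_{2n}\in\pi_{2n}R[\Omega\CP^n]$, killed by the augmentation, such that
\[R[\Omega\CP^{n+1}]\simeq R[\Omega\CP^n]\mmod v_{2n}.\]
The colimit of these algebras is $R[S^1]$.
\end{lemm}
\begin{proof}
The functor $Z\mapsto R[\Omega Z]$ from pointed connected spaces to $\Alg(R)$ is left adjoint to $E\mapsto B\mathrm{GL}_1(E)$. In particular it preserves colimits. For $k\geq1$ we have $\Map_*(S^{k+1},B\mathrm{GL}_1(E))\simeq\Omega^{\infty+k}E$, with the constant map corresponding to $0$. So $R[\Omega S^{k+1}]$ is free on a class of degree $k$ which the augmentation kills. Now apply the functor to the cofibre sequences $S^{2n+1}\to\CP^n\to\CP^{n+1}$ and to $\CP^\infty=\operatorname{colim}\CP^n$.
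\end{proof}

\begin{lemm}\label{lemm:unique}
If $E$ is an even $R$-algebra, then $Y_n=\Map_{\Alg(R)}(R[\Omega\CP^n],E)$ is connected for all $1\leq n\leq\infty$.
\end{lemm}
\begin{proof}
The augmentations give compatible base points. The space $Y_1=\Omega^{\infty+1}E$ is connected. By Lemma~\ref{lemm:cells} there are fibre sequences
\[Y_{n+1}\to Y_n\to\Omega^{\infty+2n}E,\]
and the fundamental group of the base is $\pi_{2n+1}E=0$. By induction, $Y_{n+1}$ is connected and $\pi_1Y_{n+1}\to\pi_1Y_n$ is surjective. The Milnor sequence shows that $Y_\infty=\lim Y_n$ is connected.
\end{proof}

\subsection{A recognition criterion}\label{sec:criterion}

\begin{prop}\label{prop:recognition}
Let $R$ be even, and let $T$ be an $R$-algebra such that $\pi_*T$ is free over $\pi_*R$ on $1$ and a class $\varepsilon$ of degree $1$. Assume there is a map of $R$-algebras $\psi\colon T\to R'$, where $R'$ is even and $\pi_*R\to\pi_*R'$ is injective. Then:
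\begin{enumerate}
\item There is an equivalence $T\simeq R[S^1]$ in $\Alg(R)$. Let $\rho\colon T\to R$ denote the resulting augmentation.
\item Every $R$-algebra map from $T$ to an even $R$-algebra $E$ is homotopic to $T\xrightarrow{\rho}R\to E$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f_1\colon R[\Omega\CP^1]\to T$ classify $\varepsilon$, and suppose it has been extended to $f_n\colon R[\Omega\CP^n]\to T$. By Lemma~\ref{lemm:unique}, the composite $\psi f_n$ factors through the augmentation. Hence $\psi$ kills $f_n(v_{2n})$. But $\pi_{2n}T=\pi_{2n}R$, so $\psi$ is injective on this group. Thus $f_n(v_{2n})=0$, and $f_n$ extends to $R[\Omega\CP^{n+1}]$.

In the colimit we obtain $f\colon R[S^1]\to T$. The composite $S^1\to\Omega\CP^1\to\Omega\CP^\infty$ is an equivalence. So $\pi_*R[S^1]$ is free on $1$ and the image of the generator of $R[\Omega\CP^1]$. The map $f$ sends this basis to $1,\varepsilon$, which proves (1). Part (2) is the case $n=\infty$ of Lemma~\ref{lemm:unique}.
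\end{proof}

\section{Circle actions and smooth proper algebras}\label{sec:prelim}

This section collects standard facts. We include the arguments because the base rings are not connective.

\subsection{Circle actions}
Let $B$ be an evenly graded commutative ring and $N$ a $B$-module with $\T$-action. Recall that $N^{h\T}$ is a $u$-complete $B^{h\T}$-module and that
\begin{equation}\label{eq:counit}
B\otimes_{B^{h\T}}N^{h\T}\simeq N^{h\T}/u\simeq N.
\end{equation}
The homotopy fixed point spectral sequence $\pi_*N[u]\Rightarrow\pi_*N^{h\T}$ is that of the $u$-adic tower. We index it so that $d_r$ raises the exponent of $u$ by $r$. If $d_1,\dots,d_{r-1}$ vanish, then $d_r=u^r\delta_r$ for a $B$-linear map $\delta_r\colon\pi_*N\to\pi_{*+2r-1}N$.

If all differentials vanish, the tower $\pi_*(N^{h\T}/u^r)$ has surjective transition maps. It follows that the spectral sequence degenerates if and only if $\pi_*N^{h\T}\to\pi_*N$ is surjective.

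\begin{lemm}\label{lemm:projective}
Assume that $\pi_*N$ is a projective $B$-module.
\begin{enumerate}
\item Let $B\to B'$ be a map of evenly graded commutative rings. If $d_1,\dots,d_{r-1}$ vanish for $N$, they vanish for $N\otimes_BB'$, and the map $\delta_r$ of $N\otimes_BB'$ is the base change of that of $N$.
\item If the spectral sequence degenerates, then $N$ is equivariantly equivalent to a module with trivial action.
\end{enumerate}
\end{lemm}
\begin{proof}
We have $\pi_*(N\otimes_BB')=\pi_*N\otimes_BB'$. So (1) follows by induction from naturality and $B'[u]$-linearity of the differentials. In (2), the underlying module of $N$ is a retract of a free module. Hence $N^{h\T}\to N$ has a $B$-linear section. Its adjoint is an equivariant map $N^{\mathrm{triv}}\to N$ whose underlying map is the identity.
\end{proof}

For $B=\Lambda\per$ we have $\pi_*B^{h\T}=\Lambda[[t]]\per$ and $N^{t\T}=N^{h\T}[t^{-1}]$.

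\begin{lemm}\label{lemm:perfect}
Let $B=\Lambda\per$, where $\Lambda$ is a field or $\zp$. Assume that the underlying $B$-module of $N$ is perfect.
\begin{enumerate}
\item The $B^{h\T}$-module $N^{h\T}$ is perfect, and $N$ lies in the thick subcategory generated by $B$ with its trivial action.
\item If $\Lambda$ is a field, then $\dim_{\Lambda((t))}\pi_*N^{t\T}\leq\dim_\Lambda\pi_*N$. Equality holds if and only if $\pi_*N^{h\T}$ is free, if and only if the spectral sequence degenerates.
\end{enumerate}
\end{lemm}
\begin{proof}
Each group $\pi_iN^{h\T}$ is derived $t$-complete, and its quotient by $t$ embeds in $\pi_iN$. By Nakayama's lemma for derived complete modules, it is finitely generated over $\Lambda[[t]]$. This ring is noetherian of finite global dimension, so $N^{h\T}$ is perfect. The rest of (1) follows from the equivariant equivalence $B\otimes_{B^{h\T}}N^{h\T}\simeq N$.

For (2), write $\pi_0N^{h\T}\oplus\pi_1N^{h\T}$ as a sum of $a$ copies of $\Lambda[[t]]$ and $b$ non-zero cyclic torsion modules. Then $\dim\pi_*N^{t\T}=a$, while \eqref{eq:counit} gives $\dim\pi_*N=a+2b$. The map $\pi_*N^{h\T}\to\pi_*N$ is surjective exactly when $b=0$.
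\end{proof}

\subsection{Smooth and proper algebras}\label{sec:saturated}
Let $B$ be any $\bE_\infty$-ring. Write $\Cat_B$ for the symmetric monoidal $\infty$-category of small idempotent complete $B$-linear stable $\infty$-categories. We use two general results.

First, the dualizable objects of $\Cat_B$ are the categories $\Perf(A)$ with $A$ smooth and proper over $B$ \cite[Theorem 3.15]{AG}.

Second, $\THH$ is a symmetric monoidal functor from $\Cat_B$ to $\THH(B)$-modules in cyclotomic spectra. In particular, the Frobenius $\THH(\cC)\to\THH(\cC)^{tC_p}$ is a lax symmetric monoidal transformation; see \cite{NS,AMN}.

It follows that for $A$ smooth and proper, $\THH(A)$ is a perfect $\THH(B)$-module. Hence $\HH(A/B)=B\otimes_{\THH(B)}\THH(A)$ is a perfect $B$-module.

For discrete base rings the next lemma is due to To\"en \cite{Toen}; see also \cite{Mathew}.

\begin{lemm}\label{lemm:spread}
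Let $B$ be a filtered colimit of $\bE_\infty$-rings $B_i$. Every smooth and proper $B$-algebra is Morita equivalent to the base change of a smooth and proper $B_i$-algebra for some $i$.
\end{lemm}
\begin{proof}
The $\infty$-category $\Cat_\sph$ is compactly generated \cite[Corollary 4.25]{BGT}. Its compact objects contain the unit and are closed under tensor products. Moreover, $\Cat_B$ is the $\infty$-category of modules over $\Perf(B)=\operatorname{colim}\Perf(B_i)$ in $\Cat_\sph$. So the subcategory of compact objects of $\Cat_B$ is the colimit of those of the $\Cat_{B_i}$, as a symmetric monoidal $\infty$-category.

Dualizable objects are compact, because the unit is. A duality datum consists of two objects, two maps and two homotopies, so it is defined at a finite stage.
\end{proof}

\section{Topological Hochschild homology of $2$-periodic algebras}\label{sec:THH}

The goal of this section is Theorem~\ref{ThmC}. We fix a prime $p$ and put
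\[B=\zp\per,\qquad F=B^{tC_p}.\]
Since $B$ is a $\Z$-algebra with $p$-torsion free homotopy, we have $F\simeq B^{t\T}/p$ as a $B^{t\T}$-module. Thus
\[\pi_*F=\fp((t))\per.\]
In particular, $F$ is even and $\pi_0F$ is a field.

\subsection{The rings $R$ and $T$}
Let $\sph[z]$ be the spherical monoid algebra of $\mathbb{N}$. It is an $\bE_\infty$-ring, and we map it to $\zp$ by $z\mapsto p$.

\begin{cons}\label{cons:RT}
We form the following pushouts of $\bE_\infty$-rings:
\begin{align*}
P&=\sph[z]\otimes_{\THH(\sph[z])}\THH(\zp),\\
R&=P\otimes_{\zp}B,\\
T&=P\otimes_{\THH(\zp)}\THH(B)\simeq\sph[z]\otimes_{\THH(\sph[z])}\THH(B).
\end{align*}
For an $\bE_\infty$-ring $D$ there is a natural $\bE_\infty$-map $D\to\THH(D)$. It provides the map $\zp\to P$ used here, and it makes $T$ an $\bE_\infty$-$R$-algebra. We will not use circle actions on these three rings.
\end{cons}

The following form of B\"okstedt periodicity is proved in \cite[\S 11]{BMS} and \cite{KN} after $p$-completion. We repeat the argument of \cite{KN} to see that no completion is needed here.

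\begin{lemm}\label{lemm:P}
We have $\pi_*P=\zp[\sigma]$ with $|\sigma|=2$. Hence $\pi_*R=\zp[s]\per$, where $s=\sigma\beta^{-1}$.
\end{lemm}
\begin{proof}
The ring $P$ is connective, and $P\otimes_{\THH(\Z)}\Z=\HH(\zp/\Z[z])$. The homotopy of the latter is a divided power algebra over $\zp$ on a class of degree $2$. The groups $\THH_i(\Z)$ are finitely generated, so the Postnikov tower of $\THH(\Z)$ shows that each $\pi_iP$ is finitely generated over $\zp$.

Base change along $\sph[z]\to\sph$, $z\mapsto0$, gives $P/p\simeq\THH(\fp)$. By B\"okstedt's theorem this has homotopy $\fp[\sigma]$. Nakayama's lemma now shows that $\pi_*P$ is even, torsion free, and polynomial on a lift of $\sigma$.
\end{proof}

\begin{lemm}\label{lemm:T}
The $\pi_*R$-module $\pi_*T$ is free on $1$ and a class of degree $1$.
\end{lemm}
\begin{proof}
Define $R^+$ and $T^+$ as in Construction~\ref{cons:RT}, with $B^+=\zp[\beta]$ in place of $B$. Let $d\beta\in\pi_3\THH(B^+)$ be the image of $\beta$ under Connes' operator. The classes $1$ and $d\beta$ define a map of $R^+$-modules
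\[R^+\oplus\Sigma^3R^+\to T^+.\]
Its base change along the truncation $P\to\zp$ is the map $B^+\oplus\Sigma^3B^+\to\HH(B^+/\zp)$ given by $1$ and $d\beta$. This is an equivalence, by the usual computation for a polynomial ring on one even generator. Since $R^+$ and $T^+$ are connective, the original map is an equivalence too.

Finally, $\THH$ commutes with localization of $\bE_\infty$-rings, so $T=T^+[\beta^{-1}]$ and $R=R^+[\beta^{-1}]$. The required basis is $1,\beta^{-1}d\beta$.
\end{proof}

\subsection{Two maps to even rings}
For an $\bE_\infty$-ring $D$, let $\varphi_D$ be the natural $\bE_\infty$-map
\[\THH(D)\to\THH(D)^{tC_p}\to D^{tC_p}\]
given by the Frobenius and the augmentation $\THH(D)\to D$.

\begin{lemm}\label{lemm:points}
There are maps of $\bE_\infty$-rings as follows.
\begin{enumerate}
\item A map $\psi\colon T\to R[1/p]$ under $R$ whose restriction to $\THH(B)$ is the composite $\THH(B)\to B\to R[1/p]$.
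\item A map $\varphi\colon T\to F$ whose restriction to $\THH(B)$ is $\varphi_B$.
\end{enumerate}
\end{lemm}
\begin{proof}
Since $\THH(\zp)[1/p]\simeq\Q$, we have
\[T[1/p]\simeq P[1/p]\otimes_\Q\THH(B)[1/p],\qquad R[1/p]\simeq P[1/p]\otimes_\Q B[1/p].\]
The augmentation $\THH(B)\to B$ is a retraction of $B\to\THH(B)$. It therefore induces a retraction $T[1/p]\to R[1/p]$, which gives $\psi$.

By \cite[Construction 11.5]{BMS}, the $\bE_\infty$-map $\varphi_{\sph[z]}$ factors through the augmentation $\THH(\sph[z])\to\sph[z]$. By naturality, so does the restriction of $\varphi_B$ to $\THH(\sph[z])$. The universal property of $T=\sph[z]\otimes_{\THH(\sph[z])}\THH(B)$ gives $\varphi$.
\end{proof}

From now on $F$ is an $\bE_\infty$-$R$-algebra through $R\to T\xrightarrow{\varphi}F$. Thus $\psi$ and $\varphi$ are both maps of $R$-algebras. We next identify base change along $\varphi_B$, using the duality argument of \cite{AMN,Mathew}.

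\begin{prop}\label{prop:frobenius}
Let $A$ be a smooth and proper $B$-algebra. The Frobenius induces an equivalence of $F$-modules
\[F\otimes_{\varphi_B,\THH(B)}\THH(A)\simeq\HH(A/B)^{tC_p}.\]
As a $B^{t\T}$-module, the right hand side is $\HP(A_{\fp}/\fp\per)$.
\end{prop}
\begin{proof}
For $\cC\in\Cat_B$, the composite $\THH(\cC)\to\THH(\cC)^{tC_p}\to\HH(\cC/B)^{tC_p}$ is a lax symmetric monoidal transformation. On the unit it is $\varphi_B$. Extending scalars gives a transformation
\begin{equation}\label{eq:frobenius}
F\otimes_{\varphi_B,\THH(B)}\THH(\cC)\to\HH(\cC/B)^{tC_p}
\end{equation}
of lax symmetric monoidal functors to $\Mod(F)$. Its source is symmetric monoidal.

Let $N$ and $N'$ be $B$-modules with $\T$-action, and consider the maps
\[N^{tC_p}\otimes_F(N')^{tC_p}\to(N\otimes_BN')^{tC_p},\qquad F\otimes_{B^{t\T}}N^{t\T}\to N^{tC_p}.\]
They are equivalences for $N=B$, hence for all $N$ in the thick subcategory generated by $B$. By Lemma~\ref{lemm:perfect}, this includes $N=\HH(\cC/B)$ for dualizable $\cC$.

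The first map shows that the target of \eqref{eq:frobenius} is symmetric monoidal on dualizable objects. A monoidal transformation between symmetric monoidal functors is invertible on dualizable objects, so the first claim follows. The second map identifies $\HH(A/B)^{tC_p}$ with $\HP(A/B)/p\simeq\HP(A_{\fp}/\fp\per)$.
\end{proof}

We now apply the odd cell decomposition.

\begin{prop}\label{prop:X}
For every smooth and proper $B$-algebra $A$ there is a perfect $R$-module $X$ with equivalences
\[X[1/p]\simeq R[1/p]\otimes_B\HH(A/B),\qquad F\otimes_RX\simeq\HH(A/B)^{tC_p}\]
of $R[1/p]$-modules and of $F$-modules respectively.
\end{prop}
\begin{proof}
The $T$-module $M=T\otimes_{\THH(B)}\THH(A)$ is perfect by \S\ref{sec:saturated}. By Lemma~\ref{lemm:points} and Proposition~\ref{prop:frobenius},
\[R[1/p]\otimes_{\psi,T}M\simeq R[1/p]\otimes_B\HH(A/B),\qquad F\otimes_{\varphi,T}M\simeq\HH(A/B)^{tC_p}.\]

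The ring $\pi_*R$ is even and torsion free by Lemma~\ref{lemm:P}. Together with Lemma~\ref{lemm:T}, this shows that $\psi$ satisfies the hypotheses of Proposition~\ref{prop:recognition}. We obtain a map $\rho\colon T\to R$ in $\Alg(R)$. Since $R[1/p]$ and $F$ are even, $\psi$ and $\varphi$ are homotopic in $\Alg(R)$ to the composites of $\rho$ with the unit maps.

Put $X=R\otimes_{\rho,T}M$, a perfect $R$-module. Extension of scalars of a left module depends only on the underlying $\bE_1$-map up to homotopy. So the two modules displayed above are $R[1/p]\otimes_RX$ and $F\otimes_RX$.
\end{proof}

\subsection{Semicontinuity}

\begin{lemm}\label{lemm:semicontinuity}
For every perfect $R$-module $X$ we have $\dim\pi_*(F\otimes_RX)\geq\rk\pi_*X$.
\end{lemm}
\begin{proof}
Let $\mathfrak{q}$ be the kernel of $\pi_0R\to\pi_0F$, a prime ideal of the regular ring $\zp[s]$. Neither side changes if we localize $R$ and $X$ at $\mathfrak{q}$, so we do this. Choose a regular system of parameters $x_1,\dots,x_d$ of $\pi_0R$.

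The quotient of an even $\bE_\infty$-ring by a non-zero-divisor admits an algebra structure over that ring \cite[\S 3]{Angeltveit}. Hence we have $R$-algebras
\[R_i=R/x_1\otimes_R\dots\otimes_RR/x_i,\qquad \pi_*R_i=\pi_*R/(x_1,\dots,x_i),\]
for $0\leq i\leq d$, and each $\pi_0R_i$ is a domain. Let $r_i$ be the rank of the finitely generated $\pi_*R_i$-module $V_i=\pi_*(R_i\otimes_RX)$. By Nakayama's lemma, $V_i/x_{i+1}V_i$ has rank at least $r_i$ over $\pi_*R_{i+1}$. This quotient embeds in $V_{i+1}$. Thus $\rk\pi_*X=r_0\leq r_1\leq\dots\leq r_d$.

Since $\pi_*R_d$ is a graded field, $R_d\otimes_RX$ is a sum of $r_d$ shifts of $R_d$. Therefore
\[(F\otimes_RR_d)\otimes_F(F\otimes_RX)\simeq F\otimes_RR_d\otimes_RX\]
is a sum of $r_d$ shifts of $F\otimes_RR_d$. The $x_i$ vanish in $\pi_0F$, so $\pi_*(F\otimes_RR_d)$ has dimension $2^d$. Comparing dimensions gives $\dim\pi_*(F\otimes_RX)=r_d$.
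\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Let $X$ be as in Proposition~\ref{prop:X}. The $\Q\per$-module $\HH(A/B)[1/p]$ is free of rank $h=\dim\HH_*(A_\Q/\Q\per)$, so $\rk\pi_*X=h$. By Propositions~\ref{prop:frobenius} and~\ref{prop:X}, the dimension of $\pi_*(F\otimes_RX)$ is that of $\HP_*(A_{\fp}/\fp\per)$. Now apply Lemma~\ref{lemm:semicontinuity}.
\end{proof}

\section{Degeneration in characteristic zero}

We now deduce Theorem~\ref{ThmA} (\S\ref{sec:fields}) and Theorem~\ref{ThmB} (\S\ref{sec:artinian} and \S\ref{sec:general}).

\subsection{Fields}\label{sec:fields}

\begin{proof}[Proof of Theorem \ref{ThmA}]
The three formulations are equivalent by Lemma~\ref{lemm:perfect}. Suppose that the spectral sequence of $A$ does not degenerate.

We first reduce to $K=\Q$. By Lemma~\ref{lemm:spread}, we may assume that $A=A'_K$, where $A'$ is smooth and proper over $\Lambda\per$ for a finitely generated $\Q$-subalgebra $\Lambda\subseteq K$. After inverting a non-zero element of $\Lambda$, the Hochschild homology of $A'$ is free. By Lemma~\ref{lemm:projective}(1), the spectral sequence of $A'$ has a first non-zero differential $\delta_r$. Choose a maximal ideal of $\Lambda$ modulo which $\delta_r$ is non-zero. Its residue field $L$ is a number field. By the same lemma, the spectral sequence of $A'_L$ does not degenerate.

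As $L$ is finite \'etale over $\Q$, the algebra $A'_L$ is also smooth and proper over $\Q\per$. Since $\HH(L/\Q)\simeq L$, its Hochschild homologies over $\Q\per$ and over $L\per$ agree equivariantly. So we may assume $K=\Q$.

By Lemma~\ref{lemm:spread} again, we may now assume that $A=A''_\Q$ with $A''$ smooth and proper over $\Z[1/n]\per$. After replacing $n$ by a multiple, the Hochschild homology of $A''$ is free, say of rank $h$. Choose a prime $p\nmid n$ modulo which the first non-zero differential of $A''$ remains non-zero. Then the Hochschild homology of $A''_{\fp}$ has dimension $h$, and its spectral sequence does not degenerate. Lemma~\ref{lemm:perfect}(2) gives
\[\dim\HP_*(A''_{\fp}/\fp\per)<h.\]
This contradicts Theorem~\ref{ThmC} for $A''_{\zp}$.
\end{proof}

\subsection{Artinian rings}\label{sec:artinian}
Let $(\Lambda,\m)$ be an artinian local $\Q$-algebra. Choose a coefficient field $K\subseteq\Lambda$ and put $\ell=\dim_K\Lambda$. Write $B=\Lambda\per$ and $B_0=K\per$. Let $A$ be a smooth and proper $B$-algebra, and put $h=\dim\HH_*(A_K/B_0)$.

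We need a form of Goodwillie's nil-invariance theorem \cite{Goodwillie}. The proof below uses only a finite part of his filtration, so it needs no connectivity assumption on $A$.

\begin{lemm}\label{lemm:nil}
We have $\dim_{K((t))}\HP_*(A/B)=\ell h$.
\end{lemm}
\begin{proof}
The $\T$-equivariant $\bE_\infty$-ring $C=\HH(\Lambda/K)$ is the realization of the cyclic commutative algebra $\Lambda^{\otimes_K(\bullet+1)}$. Each term is a local ring, and we filter it by the powers of its maximal ideal. This gives an equivariant multiplicative filtration $\Fil^w$ of $C$ with $C/\Fil^1=K$. The graded piece $\gr^w$ is the weight $w$ part of $\HH(\gr_\m\Lambda/K)$, and $C$ acts on it through $K$.

In positive weight and characteristic zero, Connes' periodicity operator vanishes on cyclic homology \cite{Goodwillie}, \cite[Theorem 9.9.1]{Weibel}. So for $w\geq1$, Connes' differential on $\pi_*\gr^w$ is exact. Thus $\pi_*\gr^w$ is free over the exterior algebra $\pi_*K[\T]$, and $\gr^w$ is a free $K[\T]$-module. For every $K$-module $N$ with $\T$-action, $N\otimes_K\gr^w$ is then induced from the trivial group. Hence
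\begin{equation}\label{eq:tate}
(N\otimes_K\gr^w)^{t\T}=0\qquad\text{for }w\geq1.
\end{equation}

Choose $e$ with $\m^e=0$. The augmentation $C\to\Lambda$ factors through $C/\Fil^e$. Tensoring $C/\Fil^e\to\Lambda\to K$ over $C$ with $\HH(A/B_0)$ gives equivariant maps
\[\HH(A/B_0)\otimes_CC/\Fil^e\to\HH(A/B)\to\HH(A_K/B_0).\]
The fibre of the composite has a finite filtration with quotients $\HH(A_K/B_0)\otimes_K\gr^w$ for $1\leq w<e$. By \eqref{eq:tate}, the composite is an equivalence on Tate constructions. Therefore $\HP_*(A/B)\to\HP_*(A_K/B_0)$ is surjective.

The target has dimension $h$ by Theorem~\ref{ThmA}. Lift a basis, with degrees $n_1,\dots,n_h$. Multiplication by the lifts defines a transformation
\[\bigoplus_{i=1}^h\Sigma^{n_i}(B\otimes_\Lambda V)^{t\T}\to(\HH(A/B)\otimes_\Lambda V)^{t\T}\]
of exact functors in the $\Lambda$-module $V$. It is an equivalence for $V=K$, hence for all modules of finite length. Taking $V=\Lambda$ shows that $\HP_*(A/B)$ is free of rank $h$ over $\Lambda((t))\per$.
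\end{proof}

\begin{prop}\label{prop:artinian}
The $B$-module $\HH(A/B)$ is free, and its spectral sequence degenerates.
\end{prop}
\begin{proof}
A composition series of $\Lambda$ filters $\HH(A/B)$ with $\ell$ quotients equivalent to $\HH(A_K/B_0)$. Regard $\HH(A/B)$ as a $B_0$-module. Lemmas~\ref{lemm:nil} and~\ref{lemm:perfect}(2) give
\[\ell h=\dim_{K((t))}\HP_*(A/B)\leq\dim_K\HH_*(A/B)\leq\ell h.\]
Equality in the first inequality means that the spectral sequence degenerates. Equality in the second means that all connecting maps of the filtration vanish on homotopy. In particular, $\HH_*(A/B)\to\HH_*(A_K/B_0)$ is surjective.

Lifting a basis gives a map from a free $B$-module to $\HH(A/B)$. It becomes an equivalence after applying $-\otimes_\Lambda K$. Since $\Lambda$ has finite length, it is an equivalence.
\end{proof}

\subsection{General base rings}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{ThmB}]
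Put $N=\HH(A/B)$. By Lemma~\ref{lemm:projective}(2), it suffices to show that $\pi_*N$ is finitely generated projective and that the spectral sequence degenerates. By Lemma~\ref{lemm:projective}(1), this pair of properties is preserved by base change and descends along faithfully flat maps.

Adjoining a new invertible variable $\beta$ of degree $2$ to $B$ is faithfully flat. The resulting ring is $\Lambda\per$, where $\Lambda$ is its degree zero part. So we may assume $B=\Lambda\per$. By Lemma~\ref{lemm:spread}, we may also assume that $\Lambda$ is finitely generated over $\Q$. Then $\pi_*N$ is finitely generated.

Let $\m$ be a maximal ideal of $\Lambda$, with completion $\widehat\Lambda$. Since $N$ is perfect,
\[N\otimes_\Lambda\widehat\Lambda\simeq\lim_jN\otimes_\Lambda\Lambda/\m^j.\]
By Proposition~\ref{prop:artinian}, each term on the right is free over $(\Lambda/\m^j)\per$. Each is the base change of the next, so we can choose compatible bases. Thus $\pi_*(N\otimes_\Lambda\widehat\Lambda)=\pi_*N\otimes_\Lambda\widehat\Lambda$ is free over $\widehat\Lambda\per$. As $\m$ was arbitrary, $\pi_*N$ is projective.

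Suppose that $d_1,\dots,d_{r-1}$ vanish. By Lemma~\ref{lemm:projective}(1) and Proposition~\ref{prop:artinian}, the map $\delta_r$ vanishes modulo $\m^j$ for every maximal ideal $\m$ and every $j$. By Krull's intersection theorem, $\delta_r=0$. So all differentials vanish.
\end{proof}

\section{Applications to Calabi--Yau algebras}\label{sec:CY}

Let $A$ be a smooth $B$-algebra. Put $A^e=A\otimes_BA^{\mathrm{op}}$ and $A^!=\map_{A^e}(A,A^e)$. Smoothness gives an equivalence
\[\HH(A/B)\simeq\map_{A^e}(A^!,A),\]
compatible with base change. A \emph{weak Calabi--Yau structure} of dimension $d$ is a class in $\HH_d(A/B)$ for which the corresponding map $\Sigma^dA^!\to A$ is an equivalence. A \emph{Calabi--Yau structure} is a class in $\HC^-_d(A/B)$ whose image in $\HH_d(A/B)$ is a weak one.

\begin{proof}[Proof of Corollary \ref{CorD}]
Let $B=\Lambda\per$. By Theorem~\ref{ThmB}, both maps
\[\HC^-_d(A/B)\to\HH_d(A/B)\to\HH_d(A_K/K\per)\]
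are surjective. Lift the given weak Calabi--Yau structure along them. The cofibre of the resulting map $\Sigma^dA^!\to A$ vanishes after applying $-\otimes_\Lambda K$. Since $\Lambda$ has finite length, the cofibre is zero, and the lift is a Calabi--Yau structure.

This structure identifies the Hochschild cohomology $\map_{A^e}(A,A)$ with $\Sigma^{-d}\HH(A/B)$, compatibly with reduction to $K$. The last claim now follows from Theorem~\ref{ThmB}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Angeltveit} V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008).

\bibitem{AG} B.~Antieau and D.~Gepner, \emph{Brauer groups and \'etale cohomology in derived algebraic geometry}, Geom. Topol. \textbf{18} (2014).

\bibitem{AMN} B.~Antieau, A.~Mathew, and T.~Nikolaus, \emph{On the Blumberg--Mandell K\"unneth theorem for TP}, Selecta Math. \textbf{24} (2018).

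\bibitem{BL} H.~\"O.~Bay{\i}nd{\i}r and M.~Land, \emph{Towards the classification of DGAs with polynomial homology}, arXiv:2509.14015.

\bibitem{APC} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem{BMS} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem{BGT} A.~Blumberg, D.~Gepner, and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. \textbf{17} (2013).

\bibitem{BM} A.~Blumberg and M.~Mandell, \emph{The strong K\"unneth theorem for topological periodic cyclic homology}, arXiv:1706.06846.

\bibitem{Costello} K.~Costello, \emph{The partition function of a topological field theory}, J. Topol. \textbf{2} (2009).

\bibitem{Deligne} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968).

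\bibitem{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem{Efimov} A.~Efimov, \emph{Cyclic homology of categories of matrix factorizations}, Int. Math. Res. Not. (2018).

\bibitem{Faltings} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem{Ganatra} S.~Ganatra, \emph{Cyclic homology, $S^1$-equivariant Floer cohomology and Calabi--Yau structures}, Geom. Topol. \textbf{27} (2023).

\bibitem{Goodwillie} T.~Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985).

\bibitem{HLP} D.~Halpern-Leistner and D.~Pomerleano, \emph{Equivariant Hodge theory and noncommutative geometry}, Geom. Topol. \textbf{24} (2020).

\bibitem{Hoyois} M.~Hoyois, \emph{The fixed points of the circle action on Hochschild homology}, arXiv:1506.07123.

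\bibitem{Kal08} D.~Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. \textbf{4} (2008).

\bibitem{Kal17} D.~Kaledin, \emph{Spectral sequences for cyclic homology}, in: Algebra, geometry, and physics in the 21st century, Progr. Math. \textbf{324}, 2017.

\bibitem{KKP} L.~Katzarkov, M.~Kontsevich, and T.~Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, in: From Hodge theory to integrability and TQFT, Proc. Sympos. Pure Math. \textbf{78}, 2008.

\bibitem{KS} M.~Kontsevich and Y.~Soibelman, \emph{Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry}, in: Homological mirror symmetry, Lecture Notes in Phys. \textbf{757}, 2009.

\bibitem{KN} A.~Krause and T.~Nikolaus, \emph{B\"okstedt periodicity and quotients of DVRs}, Compos. Math. \textbf{158} (2022).

\bibitem{Lurie} J.~Lurie, \emph{Rotation invariance in algebraic $K$-theory}, preprint, 2015.

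\bibitem{Mathew} A.~Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. \textbf{24} (2020).

\bibitem{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018).

\bibitem{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES \textbf{106} (2007).

\bibitem{Sabbah} C.~Sabbah, \emph{On a twisted de Rham complex}, Tohoku Math. J. \textbf{51} (1999).

\bibitem{Toen} B.~To\"en, \emph{Anneaux de d\'efinition des dg-alg\`ebres propres et lisses}, Bull. Lond. Math. Soc. \textbf{40} (2008).

\bibitem{Weibel} C.~Weibel, \emph{An introduction to homological algebra}, Cambridge University Press, 1994.

\end{thebibliography}

\end{document}
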